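# Existence of Kerr black holes with Proca hair

Claude

*Autonomous unpublished manuscript*

## Abstract

Kerr black holes with Proca hair (KBHsPH) were constructed numerically by Herdeiro, Radu and Rúnarsson. We prove that they exist. For every rotating subextremal Kerr black hole (BH), every azimuthal index $m\ge1$ and either equatorial parity, there are infinitely many Proca masses at which a curve of smooth, asymptotically flat, hairy solutions of the Einstein–complex-Proca equations branches off that BH. We first show that the energy of a test field, measured with the horizon generator, acquires arbitrarily many negative directions as the Proca mass decreases to $m\Omega_H$. We then show that each jump in their number forces a bifurcation of the full system. The proof needs no separation of variables, no smallness of the spin and no assumption on the multiplicity of the linear modes.

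## 1 Introduction

Stationary vacuum BHs are described by the Kerr family [2]. Bekenstein showed that a Proca field adds no new solutions, provided it shares the symmetries of the metric [3]. Recent no-hair theorems make the same assumption on the matter [4].

A complex field proportional to $e^{i(m\phi-wt)}$ escapes this assumption. Herdeiro and Radu found BHs with scalar hair of this form, synchronized with the horizon by $w=m\Omega_H$. They conjectured that bound states at the threshold of superradiance, or *stationary clouds*, continue to non-linear solutions whenever their energy-momentum tensor is stationary [5]. Ref. [1] supported the conjecture with a numerical construction of KBHsPH for $m=1$ and even parity.

Since then, KBHsPH have been identified with the end states of numerical evolutions of the superradiant instability [6]. The Proca equation on Kerr has been separated [7], its bound states have been approximated at small coupling [8], and the fundamental family of KBHsPH has been mapped numerically [9]. To our knowledge, existence has not been proved either for the clouds or for the hairy BHs.

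The closest theorems concern other matter. Shlapentokh-Rothman constructed scalar clouds [10]. Chodosh and Shlapentokh-Rothman constructed BHs with scalar hair for sufficiently large $m$ and a nodeless field, and listed arbitrary $m$ and excited states as an open problem [11]. Jabiri treated Vlasov matter around Kerr [12]. For the Proca field we prove the following.

**Theorem.** *Fix a Kerr BH with $0<a<M$ and horizon angular velocity $\Omega$, an integer $m\ge1$ and a parity $\Pi=\pm1$. Put $w=m\Omega$. The masses $\mu>w$ for which this BH carries a stationary Proca cloud of index $m$ and parity $\Pi$ form a bounded infinite set, whose only accumulation point is $w$.*

*This set contains a sequence $\mu_1>\mu_2>\dots\to w$ with the following property. For each $j$ there is a continuous curve $(g_\varepsilon,\mathcal A_\varepsilon)$, $0\le\varepsilon<\varepsilon_j$, of solutions of the Einstein–complex-Proca equations with mass $\mu_j$. It starts at the given Kerr metric with $\mathcal A_0=0$, and for $\varepsilon>0$:*

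**i)** *$g_\varepsilon$ is stationary, axisymmetric, asymptotically flat and not Ricci-flat;*

**ii)** *$g_\varepsilon$ and $\mathcal A_\varepsilon$ are smooth on and outside a non-degenerate bifurcate horizon, including on the axis;*

**iii)** *$\mathcal A_\varepsilon$ is synchronized with the horizon, has index $m$ and parity $\Pi$, and decays exponentially. Suitably normalized, it tends to a cloud as $\varepsilon\to0$.*

By scaling, the model with any fixed $\mu$ therefore has infinitely many bifurcation points for each $m$, each parity and each $a/M\in(0,1)$.

Several of our tools are borrowed. The field mass is used as the spectral parameter, as in [10,11]. The horizon is treated as the origin of a Euclidean plane, as in [13]. Operators singular on the axis are read as higher-dimensional Laplacians, as in [14]. The constraints are handled through their Cauchy–Riemann structure [15], and Section 4.2 uses Carter's linearized uniqueness argument in harmonic map form [2,16]. The new steps are the index theory of the Proca energy and a variational reduction of the coupled problem that allows degenerate clouds.

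Section 2 sets up the model and Section 3 treats the clouds. Section 4 constructs the hairy BHs, and Section 5 discusses the scope of the result. Two appendices contain the model elliptic problems and the proof of smoothness.

## 2 Einstein–complex-Proca model

In units $8\pi G_N=1$, and with $\mathcal F=d\mathcal A$, the action is
$$\int d^4x\sqrt{-g}\left(\tfrac12\mathcal R-\tfrac14\mathcal F_{\mu\nu}\bar{\mathcal F}^{\mu\nu}-\tfrac12\mu^2\mathcal A_\nu\bar{\mathcal A}^\nu\right).\tag{2.1}$$

### 2.1 The ansatz

We take
$$g=-N^2dt^2+R^2(d\varphi+B\,dt)^2+e^{2\lambda}(ds^2+d\theta^2),\tag{2.2}$$
with coefficients depending on $(s,\theta)\in D=(0,\infty)\times(0,\pi)$. The horizon is at $s=0$. The angle $\varphi$ co-rotates with it, so the non-rotating angle is $\phi=\varphi+\Omega t$. This is the ansatz of [1], whose radial coordinate is $r_H\cosh^2(s/2)$.

The symbols $\nabla$ and $\Delta$ refer to the flat metric on $D$. We abbreviate
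$$\sigma=NR,\qquad \nu=\log N,\qquad \mathbf b=(R/N)\nabla B .$$
A subscript $0$ denotes Kerr. With $k=\sqrt{M^2-a^2}$ and $r=M+k\cosh s$,
$$\sigma_0=k\sinh s\sin\theta,\qquad e^{2\lambda_0}=r^2+a^2\cos^2\theta,\qquad R_0^2=e^{-2\lambda_0}\,\Xi\sin^2\theta,\qquad B_0=\Omega-\frac{2Mar}{\Xi},$$
where $\Xi=(r^2+a^2)^2-a^2\sigma_0^2$. The surface gravity and angular velocity are
$$(\kappa,\Omega)=\frac{(k,a)}{2M(M+k)}.\tag{2.3}$$

A synchronized field is independent of $t$ in these coordinates. Let $\Sigma$ be a slice of constant $t$, with metric $g_\Sigma$, Hodge star $*$ and unit normal $n$. Put $\eta=\partial_\varphi$ and $\beta=B\eta$, and let $\alpha$ be the pull-back of $\mathcal A$ to $\Sigma$. The electric field is
$$E=-N^{-1}\left[d(N\mathcal A_n)+\mathcal L_\beta\alpha\right].$$

In the matter action, replace $\frac12N|E|^2dV$ by $\mu N\,\mathrm{Re}(\bar e\wedge E)-\frac12\mu^2N|e|^2dV$. Here $e$ is an auxiliary 2-form, whose equation is $E=\mu*e$. The equation for $\mathcal A_n$ becomes algebraic: $\mathcal A_n=-\mu^{-1}{*de}$. Eliminating $\mathcal A_n$ leaves the action $-H/2$ per unit time, where $\psi=(\alpha,e)$ and
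$$H(\psi)=\int_\Sigma N\left(|d\psi|^2+\mu^2|\psi|^2\right)dV+2\mu\,\mathrm{Re}\int_\Sigma\bar e\wedge\mathcal L_\beta\alpha .\tag{2.4}$$
The Proca equation is therefore $P\psi=0$, with
$$P\psi=\Big(d(N{*d\alpha})+\mu^2N{*\alpha}-\mu\mathcal L_\beta e,\ \ -d(N{*de})+\mu^2N{*e}+\mu\mathcal L_\beta\alpha\Big).\tag{2.5}$$
The spacetime field is recovered as
$$\mathcal A=\alpha+\left[\alpha(\beta)-\mu^{-1}N{*de}\right]dt.\tag{2.6}$$

For a pair $F=(F',F'')$ consisting of a 2-form and a 1-form, set $\langle F,\psi\rangle=\mathrm{Re}\int_\Sigma(\bar\alpha\wedge F'+\bar e\wedge F'')$. The symmetric bilinear form of $H$ is $H(\psi,\psi')=\langle P\psi,\psi'\rangle$.

We always impose three symmetries:

- $\mathcal L_\eta\psi=im\psi$;
- the reflection $\varphi\to-\varphi$ pulls $\psi$ back to $\bar\psi$;
- the reflection $\theta\to\pi-\theta$ preserves $g$ and pulls $(\alpha,e)$ back to $(\Pi\alpha,-\Pi e)$.

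The pair $*P\psi$ has the same symmetries. All spaces below are real vector spaces.

### 2.2 The reduced Einstein equations

Up to boundary terms and a constant factor, (2.1) reduces to
$$I=\int_D\left(\nabla\sigma\cdot\nabla\lambda+\nabla N\cdot\nabla R+\tfrac14\sigma|\mathbf b|^2\right)ds\,d\theta-\frac{H}{4\pi}.\tag{2.7}$$
Define the sources by varying the metric at fixed $\psi$:
$$-\frac{\delta H}{4\pi}=\int_D\left(S_N\,\delta\log N+S_R\,\delta\log R+S_\lambda\,\delta\lambda+S_B\,\delta B\right)ds\,d\theta .$$
Each of $S_N,S_R,S_\lambda$ is $\sigma e^{2\lambda}$ times a constant linear combination of the squared moduli of the orthonormal components of $\mu\psi$ and $d\psi$. With $\hat\eta=\eta/R$, an integration by parts gives
$$S_B=-\mu R^2e^{2\lambda}\mathcal J,\qquad \mathcal J=\mathrm{Re}*\left(\bar e\wedge\iota_{\hat\eta}d\alpha-\alpha(\hat\eta)\,d\bar e\right).$$

The Euler–Lagrange equations for $N,R,B,\lambda$ are equivalent to
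$$\begin{aligned}
\Delta\sigma&=S_\lambda, & 2\nabla\cdot(\sigma\nabla\nu)&=\sigma|\mathbf b|^2+S_\lambda+S_R-S_N,\\
\nabla\cdot(R^2\mathbf b)&=2S_B,\qquad & \Delta(\lambda+\nu)+|\nabla\nu|^2&=\tfrac34|\mathbf b|^2+S_R/\sigma .
\end{aligned}\tag{2.8}$$
Trace-free variations of the inverse metric on $D$ give the trace-free part of
$$t_{ab}=-\tfrac12\partial_a\partial_b\sigma+\partial_{(a}\sigma\,\partial_{b)}\lambda+\partial_{(a}N\,\partial_{b)}R+\tfrac14\sigma\,\mathbf b_a\mathbf b_b+\sigma e^{2\lambda}\mathcal T_{ab}.\tag{2.9}$$
Here $\mathcal T_{ab}$ is quadratic in the orthonormal components of $\mu\psi$ and $d\psi$. The two *constraints* are thus $\Theta=0$, where
$$\Theta=\Theta_1-i\Theta_2,\qquad\Theta_1=t_{ss}-t_{\theta\theta},\qquad\Theta_2=2t_{s\theta}.$$

The isometry $(t,\varphi)\to(-t,-\varphi)$ maps $\mathcal A$ to $\bar{\mathcal A}$, so it preserves the energy-momentum tensor. The four Einstein equations mixing $(t,\varphi)$ with $(s,\theta)$ then hold identically. Hence the full field equations are (2.8), $\Theta=0$ and $P\psi=0$.

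## 3 Stationary Proca clouds around Kerr

Let $(s,\tau)$ be polar coordinates on $\mathbb R^2$, and equip $\mathcal M=\mathbb R^2\times S^2$ with
$$G=(N/\kappa)^2d\tau^2+g_\Sigma .$$
For Kerr, $G_0$ is a smooth complete Riemannian metric of bounded geometry. Forms on $\Sigma$ correspond to $O(2)$-invariant forms on $\mathcal M$, and $\int_\Sigma N|\cdot|^2dV$ is a constant multiple of the squared $L^2(\mathcal M)$ norm.

The axis and the horizon have codimension two in $\mathcal M$. By logarithmic cut-offs, an identity $d\chi=\chi'$ between locally square-integrable forms holds on $\mathcal M$ as soon as it holds away from these sets.

In this section the metric is Kerr, and we write $H_\mu$ and $P_\mu$. Let $\mathcal H$ be the Hilbert space of symmetric pairs with $\psi,d\psi\in L^2(\mathcal M)$. A *cloud* is a non-zero element of the kernel of $H_\mu$ in $\mathcal H$.

### 3.1 Counting negative directions

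**Proposition 1.** *For $\mu>w$, the form $H_\mu$ is the sum of a coercive form and a compact one. The masses $\mu>w$ at which it is degenerate form a bounded set with no accumulation point in $(w,\infty)$. Its Morse index tends to infinity as $\mu\downarrow w$.*

*Proof.* On forms of index $m$ we have $\mathcal L_\beta\chi=imB\chi+dB\wedge\iota_\eta\chi$. Therefore
$$|\mathcal L_\beta\chi|\le N\Lambda[B]\,|\chi|,\qquad \Lambda[B]=\frac{m|B|+e^{-\lambda}R|\nabla B|}{N}.\tag{3.1}$$
Since $B_0=O(s^2)$ at the horizon, $\Lambda[B_0]$ is bounded, and it tends to $w$ at infinity. In particular $H_\mu$ is coercive for $\mu>\sup\Lambda[B_0]$.

Fix $\mu>w$. Using a cut-off in $s$ that varies slowly and far out, write $B_0=B'+B''$, with $B'$ compactly supported and $\sup\Lambda[B'']<\mu$. The form (2.4) with $B''$ in place of $B_0$ is coercive. The remainder is a constant multiple of
$$\mathrm{Re}\int_{\mathcal M}\bar e\wedge\left(\mathcal L_{B'\eta}\alpha\wedge d\tau\right).$$

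Suppose $(\alpha_i,e_i)\rightharpoonup0$ in $\mathcal H$. Both 2-forms in this integral tend weakly to zero in $L^2$, and the second has fixed compact support. Their exterior derivatives are bounded in $L^2$, because $d$ commutes with $\mathcal L_{B'\eta}$ and (3.1) also applies to $d\alpha_i$. The div–curl lemma [17] states that the wedge product of two such sequences tends to zero as a distribution. So the remainder is compact.

Thus $P_\mu:\mathcal H\to\mathcal H^*$ is Fredholm of index zero, and $H_\mu$ has finite Morse index. The family is polynomial in $\mu$ and invertible for large $\mu$. The analytic Fredholm theorem gives the second statement.

For the last statement, take
$$\alpha=e^{im\varphi}\chi_1(s-T)\chi_2(\theta)\,e^{\lambda_0}ds,\qquad e=-i*\alpha .$$
Here $\chi_1\in C_c^\infty(0,1)$ and $\chi_2\in C_c^\infty(0,\pi)$ are real and non-zero, and $\chi_2$ has parity $\Pi$. Then
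$$H_w(\psi)=\int_\Sigma\left[N_0|d\psi|^2+2w(wN_0-mB_0)|\alpha|^2\right]dV .$$
The first term is at most $Ce^{-2T}\int|\alpha|^2dV$. In the second, $wN_0-mB_0=-wM/r+O(r^{-2})$, and $r$ is comparable to $e^T$ on the support. Hence $H_w(\psi)<0$ for all large $T$.

Disjoint supports give subspaces of any finite dimension on which $H_w$ is negative definite. On each of them $H_\mu$ stays negative definite for $\mu$ near $w$. *(q.e.d.)*

The index is locally constant wherever $H_\mu$ is non-degenerate. It must therefore jump at an infinite sequence of cloud masses tending to $w$. **These are the masses $\mu_j$ of the Theorem.**

### 3.2 Decay and regularity

For $\delta>0$, define two Banach spaces, with norms computed from $G_0$:

- $\mathcal Y$ consists of the $\psi\in\mathcal H$ such that $\Psi=(\psi,d\psi)$ obeys $e^{\delta r}\Psi\in W^{1,2}\cap W^{1,8}(\mathcal M)$;
- $\mathcal Z$ consists of the pairs $F$ such that $*F$ has the symmetries of $\psi$, and $e^{\delta r}F\wedge d\tau$ and $e^{\delta r}d(F\wedge d\tau)$ lie in $L^2\cap L^8(\mathcal M)$.

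By Sobolev embedding, $e^{\delta r}\Psi$ is bounded in $C^{0,1/2}(\mathcal M)$ for $\psi\in\mathcal Y$.

**Proposition 2.** *Fix $\mu>w$ and take $\delta$ small. If $\psi\in\mathcal H$ solves $P_\mu\psi=F\in\mathcal Z$ weakly, then $\psi\in\mathcal Y$. Clouds are smooth on $\mathcal M$.*

*Proof.* The Fredholm property gives, for some $r_1$ and all $\psi'\in\mathcal H$,
$$\|\psi'\|_{\mathcal H}\le C\left(\|P_\mu\psi'\|_{\mathcal H^*}+\|\psi'\|_{L^2(r\le r_1)}\right).$$
Let $\chi=e^{\delta\min(r,L)}$. Since $\beta(\chi)=0$ and $|d\chi|\le C\delta\chi$,
$$|H_\mu(\chi\psi,\psi')-H_\mu(\psi,\chi\psi')|\le C\delta\,\|\chi\psi\|_{\mathcal H}\|\psi'\|_{\mathcal H}.$$
For small $\delta$, these two estimates bound $\chi\psi$ in $\mathcal H$ uniformly in $L$. Hence $e^{\delta r}\Psi\in L^2$.

Equation (2.5) determines the codifferential $d_G^*d\psi$. Its exterior derivative,
$$\mu^2d(N{*\psi})+\mu\left(-\mathcal L_\beta de,\ \mathcal L_\beta d\alpha\right)=dF,\tag{3.2}$$
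determines $d_G^*\psi$. Together they give the elliptic system
$$(d+d_G^*)\Psi=\mathcal V\Psi+\tilde F,\qquad|\tilde F|\le C\,(|F|+|dF|)/N.\tag{3.3}$$
The matrix $\mathcal V$ is built algebraically from $G$, $B\,d\tau$ and $\eta\otimes d(B\,d\tau)$. It is bounded by (3.1), and it is smooth for Kerr.

Apply interior estimates on unit balls, successively in $L^2$, $L^4$ and $L^8$, and sum over a uniformly locally finite cover. This gives $\psi\in\mathcal Y$. When $F=0$, elliptic regularity gives smoothness. *(q.e.d.)*

From now on $\mu_*$ is one of the $\mu_j$, and $\psi_1,\dots,\psi_d$ is a basis of the kernel of $H_{\mu_*}$. Choose smooth $F_1,\dots,F_d\in\mathcal Z$, compactly supported away from the axis and horizon, with $\langle F_i,\psi_{i'}\rangle=\delta_{ii'}$. By Proposition 2 and the Fredholm alternative,
$$(\psi,y)\mapsto\Big(P_{\mu_*}\psi-\sum_iy_iF_i,\ \ \big(\langle F_i,\psi\rangle\big)_{i=1}^d\Big)\tag{3.4}$$
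is an isomorphism $\mathcal Y\times\mathbb R^d\to\mathcal Z\times\mathbb R^d$.

## 4 Kerr BHs with Proca hair

We keep $\kappa$ and $\Omega$ fixed and let $\mu$ vary. A rescaling at the end restores $\mu=\mu_*$.

### 4.1 Equations and boundary conditions

Write
$$\sigma=\sigma_0e^h,\qquad N=N_0e^u,\qquad B=B_0+pf,\qquad\lambda=\lambda_0+l,\qquad l=h-u+q,$$
where $p=\sinh s/(\cosh^2s\,\sin\theta)$.

Let $\mathsf E^j_\varrho$ be the space of functions on $\mathbb R\times(\mathbb R/2\pi\mathbb Z)$ that are even in both $s$ and $\theta$, and whose product with $\cosh^\varrho s$ has finite $C^{j,1/2}$ norm. Let $\mathsf O^j_\varrho$ be the corresponding space of functions odd in both variables. The spaces $C^{1,1/2}_\varrho(\bar D)$ and $L^\infty_\varrho(D)$ carry the same weight. Invariance under $\theta\to\pi-\theta$ is always understood.

The Banach space $\mathcal X$ consists of the quadruples $(h,u,f,q)$ with
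$$h-c\in\mathsf E^2_{3/2},\qquad u\in\mathsf E^2_{3/4},\qquad f\in\mathsf O^2_{3/4},\qquad q\in C^{1,1/2}_{3/4}(\bar D),\qquad\Delta q\in L^\infty_{3/4},$$
where the constant $c$ is free, $q=0$ on the axis, and $q=2u-h$ on the horizon. These requirements encode the boundary conditions:

**i)** at infinity, $N\to1$ and $B\to\Omega$;

**ii)** on the axis, $|\partial_\theta R|=e^\lambda$, so there is no conical defect;

**iii)** on the horizon, $B=0$ and $\partial_sN=\kappa e^\lambda$.

No Neumann condition is imposed on $\lambda$. It will follow from the constraints.

Introduce the operators
$$L_i=\Delta+i\coth s\,\partial_s+i\cot\theta\,\partial_\theta\quad(i=1,2),\qquad L'=L_1-\frac1{\sinh^2s}-\frac1{\sin^2\theta}.$$
Put $\mathcal Df=\nabla f+f\nabla\log p$, and define $z$ by $R^3/N=e^z\cosh^4s\,\sin^3\theta/\sinh s$. Then
$$z=z_0+3h-4u,\qquad\mathbf b=\frac{pR}{N}\left(p^{-1}\nabla B_0+\mathcal Df\right).$$
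After subtraction of the Kerr equations, (2.8) becomes
$$\begin{aligned}
L_2h+|\nabla h|^2&=S_\lambda/\sigma,\\
L_1u+\nabla h\cdot\nabla(\nu_0+u)-\tfrac12\left(|\mathbf b|^2-|\mathbf b_0|^2\right)&=(S_\lambda+S_R-S_N)/(2\sigma),\\
L'f+\frac{2f}{\cosh^2s}+\nabla z\cdot\mathcal Df+p^{-1}\nabla B_0\cdot\nabla(3h-4u)&=-2\mu\frac{N}{pR}\,e^{2\lambda}\mathcal J,\\
\Delta(h+q)+2\nabla\nu_0\cdot\nabla u+|\nabla u|^2-\tfrac34\left(|\mathbf b|^2-|\mathbf b_0|^2\right)&=S_R/\sigma .
\end{aligned}\tag{4.1}$$

We claim that (4.1) defines a real-analytic map from $\mathcal X\times\mathcal Y\times\mathbb R$ to
$$\mathcal W=\mathsf E^0_{3/2}\times\mathsf E^0_{3/4}\times\mathsf O^0_{3/4}\times L^\infty_{3/4},$$
and that $P\psi$ defines a real-analytic map to $\mathcal Z$.

*The left-hand sides.* The functions $z_0$, $\nu_0-\log\tanh s$ and $\log(pR_0/N_0)$ are smooth and even, with derivatives $O(e^{-s})$. The vector $p^{-1}\nabla B_0$ is smooth and $O(e^{-2s})$. The singular factors $1/\sinh s$ and $1/\sin\theta$ in the lower-order terms multiply only functions that are odd in the corresponding variable. Such a division costs one derivative. Counting parities and weights, and using Appendix A for the leading operators, gives the stated targets.

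*The sources.* The surface $\{\tau,\varphi\in\{0,\pi\}\}\subset\mathcal M$ is a smooth cylinder with signed coordinates $(s,\theta)$. The Kerr orthonormal frame extends smoothly along it. Each component of $\Psi$ is Hölder continuous there, has a definite parity in each variable, and decays faster than any power of $e^{-s}$. So $S_N/\sigma$, $S_R/\sigma$ and $S_\lambda/\sigma$ lie in every $\mathsf E^0_\varrho$.

The function $\mathcal J$ is odd in $\theta$, being the azimuthal component of an axisymmetric 1-form. It is odd in $s$, being a component with one $ds$ leg of an $O(2)$-invariant form. So $\mathcal J$ lies in every $\mathsf O^0_\varrho$.

*The Proca operator.* We have
$$G=e^{2l}G_0+(e^{2u}-e^{2l})(N_0/\kappa)^2d\tau^2+(e^{2h-2u}-e^{2l})R_0^2\,d\varphi^2.\tag{4.2}$$
The two brackets are Lipschitz, and vanish on the horizon and the axis respectively. Hence $G$ is uniformly Lipschitz on $\mathcal M$. Also $\Lambda[B]$ is bounded. Formulas (2.5) and (3.2) then show that $P:\mathcal Y\to\mathcal Z$ is bounded.

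All these maps are built from bounded multilinear operations and exponentials, so they are analytic.

### 4.2 The linearization at Kerr

**Proposition 3.** *The linearization of (4.1) at Kerr, with $\psi=0$, is an isomorphism $\mathcal X\to\mathcal W$.*

*Proof.* By Appendix A, the linearized first equation is onto, and its kernel consists of the constants. For fixed $h$, the next two are $(L_1u,L'f)$ plus terms that map boundedly into $\mathsf E^1_{7/4}\times\mathsf O^1_{7/4}$, and are therefore compact. The first three equations thus define a Fredholm map of index one on the triples $(h,u,f)$.

Continuity of $q$ requires $2u=h$ at the two corners of $D$. By equatorial symmetry this is one condition. When it holds, the last equation determines $q$ uniquely (Appendix A). The total index is zero, so it suffices to prove injectivity.

Denote an element of the kernel by dots. Then $\dot h$ is constant, and the variation of the flux $\int_0^\pi R^2\mathbf b_s\,d\theta$ is independent of $s$. For Kerr this flux equals $8J$, where $J=aM$, and $(k,J)$ are coordinates on the Kerr family. Subtract from $(\dot N,\dot R,\dot B)$ the Kerr variation that has $\dot k/k=\dot h$ and the same flux variation. We show that the difference, still denoted by dots, vanishes. It has $\dot\sigma=0$ and zero flux variation.

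Let $X=R^2$, and define the twist potential by $(\partial_\theta Y,-\partial_sY)=X\mathbf b$. The vacuum equations give
$$\nabla\cdot(\sigma_0\nabla\log X)=-\sigma_0|\nabla Y|^2/X^2,\qquad\nabla\cdot(\sigma_0\nabla Y/X^2)=0 .$$
Put $U_1=\nabla X/X$, $U_2=\nabla Y/X$ and $\xi=(\dot X/X,\dot Y/X)$. The linearized equations are
$$L_1\xi_1=-2U_2\cdot(\nabla\xi_2+\xi_2U_1-\xi_1U_2),\qquad L_1\xi_2=2U_2\cdot\nabla\xi_1+\left(|U_1|^2+|U_2|^2\right)\xi_2 .$$
They imply
$$\tfrac12L_1|\xi|^2=|\nabla\xi_1+\xi_2U_2|^2+|\nabla\xi_2-\xi_1U_2|^2+|\xi_2U_1-\xi_1U_2|^2\ge0 .$$

The function $\dot Y$ is constant on each half of the axis. The flux variation vanishes, so both constants may be set to zero. Integrating in $\theta$ from the nearer half gives $|\xi_2|\le Ce^{-3s/4}$. The same bound holds for $\xi_1=-2\dot N/N$.

Now $L_1\log\sigma_0=0$, and $\log\sigma_0\to-\infty$ on the axis and horizon. Apply the maximum principle to $|\xi|^2+\epsilon\log\sigma_0$ on $s<T$. Letting $\epsilon\downarrow0$ and then $T\to\infty$ gives $\xi=0$. Hence $\dot N=\dot R=0$ and $\nabla\dot B=0$. Since $\dot B$ vanishes on the horizon, $\dot B=0$.

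The original $(\dot N,\dot R,\dot B)$ is therefore a Kerr variation. It preserves $\Omega=\lim_{s\to\infty}B$. It also preserves $\kappa$, which is the value of $\partial_sN/|\partial_\theta R|$ at the corners. The map $(k,a)\mapsto(\kappa,\Omega)$ in (2.3) preserves rays and is homogeneous of degree $-1$, so its derivative is invertible. The variation is thus zero, and then $\dot q=0$. *(q.e.d.)*

### 4.3 Reduction to finite dimensions

For $x\in\mathbb R^d$, consider (4.1) together with
$$P\psi=\sum_iy_iF_i,\qquad\langle F_i,\psi\rangle=x_i.\tag{4.3}$$
The unknowns are the metric, $\psi$ and $y\in\mathbb R^d$. At Kerr, with $\psi=0$ and $\mu=\mu_*$, the linearization is block diagonal. Its blocks are invertible by Proposition 3 and (3.4).

The analytic implicit function theorem gives a locally unique solution, analytic in $(x,\mu)$ near $(0,\mu_*)$. At $x=0$ it is Kerr, with $\psi=0$ and $y=0$. Interior elliptic regularity, applied in turn to (4.1) and (3.3), makes it smooth over the open strip $D$.

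The Proca equation has now been reduced to $y(x,\mu)=0$. Let $K(\mu)=\partial_xy(0,\mu)$ and $\psi_i(\mu)=\partial_{x_i}\psi(0,\mu)$. Differentiating (4.3) gives
$$K_{ii'}(\mu)=H_\mu\big(\psi_i(\mu),\psi_{i'}(\mu)\big).$$
It also shows that the span of the $\psi_i(\mu)$ is an $H_\mu$-orthogonal complement of
$$\mathcal H'=\{\psi\in\mathcal H:\langle F_i,\psi\rangle=0\text{ for all }i\}.$$

The space $\mathcal H'$ is complementary to the kernel of $H_{\mu_*}$. So $H_\mu|_{\mathcal H'}$ is non-degenerate and has constant index for $\mu$ near $\mu_*$. Consequently, **$K(\mu)$ is invertible for nearby $\mu\ne\mu_*$, and its Morse index differs on the two sides of $\mu_*$.**

### 4.4 The constraints

**Proposition 4.** *Let $v=v^s\partial_s+v^\theta\partial_\theta$, where $v^s+iv^\theta=\coth\zeta$ and $\zeta=s+i\theta$. Put $\ell_i=\langle F_i,\mathcal L_v\psi\rangle$. The solutions of Section 4.3 satisfy*
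$$\lim_{T\to\infty}\int_0^\pi\Theta_1(T,\theta)\,d\theta=\frac{y\cdot\ell}{2\pi},\tag{4.4}$$
*locally uniformly in $(x,\mu)$. If $y=0$, then $\Theta=0$, and the normal derivative of $\lambda$ vanishes on the axis and horizon.*

*Proof.* By (2.9), $\Theta$ is continuous on $\bar D$. Subscripts on scalar functions now denote derivatives. The parities of $N$ and $R$ give
$$\begin{aligned}
\text{on the axis:}&\quad\Theta_1=-\sigma_\theta\lambda_\theta, &&\Theta_2=N(R_\theta\lambda_s-R_{s\theta})=0,\\
\text{on the horizon:}&\quad\Theta_1=\sigma_s\lambda_s, &&\Theta_2=R(N_s\lambda_\theta-N_{s\theta})=0.
\end{aligned}\tag{4.5}$$
The last equalities use the boundary conditions ii) and iii). Thus $\Theta$ is real on $\partial D$ and vanishes at the corners.

For large $s$, put $\gamma=\lambda+\nu=\gamma_0+h+q$. The second and third terms of (2.9) combine into $\sigma_{(a}\gamma_{b)}-\sigma\nu_a\nu_b$. Since $\Theta=0$ for Kerr, the weights in $\mathcal X$ give
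$$\Theta_1=e^c\left(\sigma_{0,s}\,q_s-\sigma_{0,\theta}\,q_\theta\right)+O(e^{-s/2}),\qquad\Theta=O(e^{s/4}).\tag{4.6}$$

Written for a general metric on $D$, the reduced action is invariant under diffeomorphisms of $D$. Vary it along a compactly supported vector field $V$, and use (2.8) and (4.3). Only the trace-free metric variation and the variation of $\psi$ contribute. Identifying $V$ with $V^s+iV^\theta$ and integrating by parts, we obtain
$$2\,\mathrm{Re}\int_DV\,\partial_{\bar\zeta}\Theta\;ds\,d\theta=\frac1{2\pi}\sum_iy_i\langle F_i,\mathcal L_V\psi\rangle.\tag{4.7}$$
So $\partial_{\bar\zeta}\Theta$ has compact support in $D$, and (4.7) extends to every smooth $V$ on $D$.

Take $V=\coth\zeta$ and apply the divergence theorem on $s<T$. The axis contributes nothing, because $\Theta\coth\zeta$ is real there. The horizon contributes nothing, because it is imaginary there. Small arcs around the simple poles $\zeta=0,i\pi$ contribute nothing in the limit, because $\Theta$ vanishes at the corners. What remains is $\int_0^\pi\mathrm{Re}(\Theta\coth\zeta)|_{s=T}\,d\theta$. Since $\coth\zeta=1+O(e^{-2s})$, this proves (4.4).

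If $y=0$, then $\Theta$ is holomorphic. Schwarz reflection extends it to an entire $2\pi i$-periodic function bounded by $Ce^{|s|/4}$. Its Laurent series in $e^\zeta$ therefore reduces to a constant, which is zero by the corner value. The Neumann conditions follow from (4.5). *(q.e.d.)*

### 4.5 The bifurcation

When $d>1$, a jump in the index of $K$ need not by itself produce non-trivial zeros of $y$. It does once the zeros are known to be critical points of a function.

**Proposition 5.** *Near $(0,\mu_*)$ there is an analytic function $\Phi(x,\mu)$ whose critical points in $x$ are exactly the zeros of $y$. Its Hessian at $x=0$ is $K(\mu)$.*

*Proof.* Fix $\mu$, and let $\delta$ denote the differential in $x$. Let $I_T$ be (2.7) with the gravitational integral restricted to $s<T$. By (2.8) and (4.3), the bulk part of $\delta I_T$ is $-y\cdot\delta x/2\pi+o(1)$. Here and below, $o(1)$ is locally uniform in $x$ as $T\to\infty$.

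By ii) and iii), the boundary terms on each half of the axis and on the horizon are
$$-\delta\int Ne^\lambda\,ds\qquad\text{and}\qquad-\kappa\,\delta\int Re^\lambda\,d\theta .$$
Both are exact. The boundary term at $s=T$ is
$$\int_0^\pi\left(\sigma_s\,\delta\gamma+\gamma_s\,\delta\sigma-2\sigma\nu_s\,\delta\nu+\tfrac12R^2\mathbf b_s\,\delta B\right)d\theta .$$
Its last two terms are $O(e^{-T/2})$. Up to the same error, the first two equal
$$(\sigma_{0,s}+\sigma_0\gamma_{0,s})\,\delta(e^c)+\sigma_{0,s}\,\delta(e^cq)+e^c(\sigma_0q_s-\sigma_{0,s}q)\,\delta c .$$
Only the last summand can fail to be exact.

Integrate the first formula of (4.6) by parts in $\theta$, using $q=0$ on the axis, $\sigma_{0,\theta\theta}=-\sigma_0$ and $\sigma_{0,s}-\sigma_0=O(e^{-s})$. This gives
$$\int_0^\pi e^c(\sigma_0q_s-\sigma_{0,s}q)\,d\theta=\int_0^\pi\Theta_1\,d\theta+o(1)=\frac{y\cdot\ell}{2\pi}+o(1).$$

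The integral of $\delta I_T$ around any closed loop in $x$ is zero. Letting $T\to\infty$ shows that the 1-form
$$y\cdot\delta x-(y\cdot\ell)\,\delta c$$
has vanishing loop integrals. Its radial primitive $\Phi$ is analytic in $(x,\mu)$ and satisfies
$$\nabla_x\Phi=\left(\mathbb 1-\nabla_xc\;\ell^{\mathsf T}\right)y .$$
Since $\ell=O(|x|)$, the matrix is invertible for small $x$ and equals $\mathbb 1$ at $x=0$. *(q.e.d.)*

We now use two published results.

*Bifurcation of critical points* [18]. Let $\Phi$ be $C^2$ near $(0,\mu_*)\in\mathbb R^d\times\mathbb R$, with $\nabla_x\Phi(0,\mu)=0$. Suppose that the Hessian at $x=0$ is invertible for $\mu\ne\mu_*$ and has different Morse indices on the two sides of $\mu_*$. Then critical points with $x\ne0$ accumulate at $(0,\mu_*)$.

*Curve selection* [19]. Every point in the closure of a semianalytic set is the initial point of an analytic arc that lies in the set for positive values of its parameter.

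Applied to the set $\{y=0,\ x\neq0\}$, they give an analytic arc $(x(\varepsilon),\mu(\varepsilon))$ starting at $(0,\mu_*)$, with $y=0$ and $x(\varepsilon)\ne0$ for $\varepsilon>0$. By Proposition 4, all the field equations hold along it. Appendix B shows that these solutions are smooth and asymptotically flat, with a regular bifurcate horizon.

Since $x\ne0$, we have $\psi\ne0$. The energy density $\frac12(|d\psi|^2+\mu^2|\psi|^2)$ is then positive somewhere, so the metric is not Ricci-flat. If $x(\varepsilon)=\varepsilon^n\hat x+O(\varepsilon^{n+1})$ with $\hat x\ne0$, then $\varepsilon^{-n}\psi$ tends in $\mathcal Y$ to the cloud $\sum_i\hat x_i\psi_i$.

Finally, $(g,\mathcal A,\mu)\mapsto(L^2g,L\mathcal A,\mu/L)$ maps solutions to solutions and preserves synchronization. Taking $L=\mu(\varepsilon)/\mu_*$ fixes the Proca mass at $\mu_*$ along the whole curve. This proves the Theorem.

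## 5 Discussion

KBHsPH bifurcate from Kerr at every subextremal spin and for every $m\ge1$, including the value $m=1$ studied in [1,6,9]. The Theorem also gives an infinite tower of bifurcation points, and solutions of odd parity, whose clouds were anticipated in [1]. The mechanism is the attractive $1/r$ tail of the lapse. It makes the index of the co-rotating energy unbounded, and the variational structure turns each jump of that index into hair.

The result is local. It does not follow the branches to Proca stars or to extremal BHs, and it does not address stability. We have proved bifurcation at every cloud mass where the index jumps, but have not excluded further cloud masses where it does not. For a degenerate cloud, the proof gives at least one branch and does not count them.

## Appendix A. The model operators

**Polar coordinates.** Let $F(\rho,Z)$ be $C^{j,1/2}$ for $\rho\ge0$, where $Z$ stands for any further variables, and let $n$ be an integer. Then $Fe^{in\vartheta}$ is $C^{j,1/2}$ in the Cartesian coordinates $(\rho\cos\vartheta,\rho\sin\vartheta,Z)$ if and only if
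$$\partial_\rho^iF(0,Z)=0\quad\text{for all }i\le j\text{ with }i\notin\{|n|,|n|+2,\dots\}.\tag{A.1}$$
The two norms are then locally equivalent.

Necessity follows from the Taylor polynomial at $\rho=0$. Sufficiency is immediate for $j=0$. For the inductive step, the complex Cartesian derivatives of $Fe^{in\vartheta}$ are $(\partial_\rho F\mp nF/\rho)e^{i(n\pm1)\vartheta}$. For $n\neq0$ we have $F/\rho=\int_0^1(\partial_\rho F)(t\rho,Z)\,dt$. The new coefficients are therefore $C^{j-1,1/2}$, and they obey (A.1) with $n\pm1$ in place of $n$.

**The operators $L_1$, $L_2$ and $L'$.** By repeated use of (A.1), $\mathsf E^j_\varrho$ is a weighted Hölder space of rotation-invariant functions on $\mathbb H^{i+1}\times S^{i+1}$, for $i=1,2$. On these functions $L_i$ is the Laplacian. Similarly, $f\mapsto fe^{i(\tau+\varphi)}$ identifies $\mathsf O^j_\varrho$ with one Fourier mode on $\mathbb H^2\times S^2$, on which the Laplacian acts as $L'$.

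For $0<\varrho<i$,
$$L_i\cosh^{-\varrho}s=-\varrho\left(i+\cosh^{-2}s-\varrho\tanh^2s\right)\cosh^{-\varrho}s\le-\varrho(i-\varrho)\cosh^{-\varrho}s .$$
This barrier, an exhaustion by compact domains and the Schauder estimates give existence. The maximum principle gives uniqueness. Hence the following are isomorphisms:
$$L_2:\mathsf E^2_{3/2}\to\mathsf E^0_{3/2},\qquad L_1:\mathsf E^2_{3/4}\to\mathsf E^0_{3/4},\qquad L':\mathsf O^2_{3/4}\to\mathsf O^0_{3/4}.$$

**The Dirichlet problem for $q$.** Suppose $2u=h$ at the corners. Subtract $\chi(s)(2u-h)(0,\theta)$ from $q$, where $\chi$ is a cut-off equal to one near $s=0$. This leaves zero boundary data and a source in $L^\infty_{3/4}$.

The barrier $e^{-3s/4}\cos\frac78(\theta-\frac\pi2)$ gives a unique solution that is $O(e^{-3s/4})$. Odd reflection across the sides of $D$ and interior $W^{2,4}$ estimates place it in $C^{1,1/2}_{3/4}(\bar D)$.

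## Appendix B. Smoothness and asymptotics

Consider a solution with $y=0$. We prove by induction on $j$ that $e^{\delta r}\Psi$ is bounded in $C^{j,1/2}(\mathcal M)$ and that
$$h-c\in\mathsf E^{j+2}_{3/2},\qquad u,\ l-c\in\mathsf E^{j+2}_{3/4},\qquad f\in\mathsf O^{j+2}_{3/4}.$$

For $j=0$, only $l$ needs attention. By the Neumann conditions of Proposition 4, its even extension solves the last equation of (4.1) weakly across $\partial D$. The other terms of that equation lie in $\mathsf E^0_{3/4}$, so Schauder estimates apply.

Assume the statement for $j$. The tensors multiplying the two brackets in (4.2) have Cartesian components with Fourier modes $0$ and $\pm2$. The brackets are even and vanish at the corresponding centre of rotation. So (A.1) gives $G\in C^{j+2,1/2}$.

The Cartesian components of $\eta\otimes pf\,d\tau$ are smooth combinations of $fe^{\pm i\tau}e^{\pm i\varphi}$, hence $C^{j+2,1/2}$. Also $pf\,d\tau\in C^{j,1/2}$, since $f/(\sinh s\sin\theta)$ is even and $C^{j,1/2}$. By the Leibniz rule, $\eta\otimes d(B\,d\tau)\in C^{j,1/2}$.

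Thus $\mathcal V$ is uniformly $C^{j,1/2}$, and Schauder estimates for (3.3) bound $e^{\delta r}\Psi$ in $C^{j+1,1/2}$. As in Section 4.1, the sources then lie in $\mathsf E^{j+1}_\varrho$ or $\mathsf O^{j+1}_\varrho$ for every $\varrho$. Schauder estimates for (4.1), taken in the order $h,f,u,l$, complete the induction.

**Infinity.** Use the radius $\hat r=\frac k2e^{s+c}$ and the non-rotating angle $\phi$. In the associated Cartesian coordinates, $g$ differs from the Minkowski metric by $O(\hat r^{-3/4})$, and each derivative gains a factor $\hat r^{-1}$. This is faster than the $\hat r^{-1/2}$ threshold for a well-defined ADM mass. The Proca field decays exponentially.

**The horizon.** Put $U=-se^{-\kappa t}$ and $V=se^{\kappa t}$. Then
$$s^2=-UV,\qquad ds^2-\kappa^2s^2dt^2=-dU\,dV,\qquad s^2dt=\frac{V\,dU-U\,dV}{2\kappa}.$$
A smooth even function of $s$ is a smooth function of $s^2$. By iii), the functions $B/s^2$ and $(N^2-\kappa^2s^2e^{2\lambda})/s^4$ are smooth in $s^2$ and on $S^2$. So (2.2) is smooth and non-degenerate in the coordinates $(U,V)$ up to $UV=0$. That set is a bifurcate Killing horizon with surface gravity $\kappa>0$.

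A smooth $O(2)$-invariant form on $\mathcal M$ is built from $s\,ds$ and forms on $S^2$ depending smoothly on $s^2$. Hence $\alpha$ and $s^{-2}N{*de}$ are smooth in the new coordinates. By (2.6), so is $\mathcal A$.

## References

[1] C. Herdeiro, E. Radu and H. Rúnarsson, Class. Quantum Grav. 33 (2016) 154001, arXiv:1603.02687.

[2] B. Carter, Phys. Rev. Lett. 26 (1971) 331; D. C. Robinson, Phys. Rev. Lett. 34 (1975) 905.

[3] J. D. Bekenstein, Phys. Rev. D 5 (1972) 1239 and 2403.

[4] S. Alexakis, arXiv:2612.32747.

[5] C. Herdeiro and E. Radu, Phys. Rev. Lett. 112 (2014) 221101; Int. J. Mod. Phys. D 23 (2014) 1442014.

[6] W. E. East and F. Pretorius, Phys. Rev. Lett. 119 (2017) 041101; C. Herdeiro and E. Radu, arXiv:1706.06597.

[7] V. P. Frolov, P. Krtouš, D. Kubizňák and J. E. Santos, Phys. Rev. Lett. 120 (2018) 231103; S. R. Dolan, arXiv:1806.01604.

[8] M. Baryakhtar, R. Lasenby and M. Teo, arXiv:1704.05081.

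[9] N. M. Santos, C. L. Benone, L. C. B. Crispino, C. Herdeiro and E. Radu, JHEP 07 (2020) 010, arXiv:2004.09536.

[10] Y. Shlapentokh-Rothman, arXiv:1302.3448.

[11] O. Chodosh and Y. Shlapentokh-Rothman, arXiv:1510.08025 and arXiv:1510.08024.

[12] F.-E. Jabiri, arXiv:2202.10245.

[13] A. Adam, S. Kitchen and T. Wiseman, Class. Quantum Grav. 29 (2012) 165002.

[14] H. Andréasson, M. Kunze and G. Rein, arXiv:1212.5028.

[15] T. Wiseman, Class. Quantum Grav. 20 (2003) 1137.

[16] G. Weinstein, Commun. Pure Appl. Math. 43 (1990) 903.

[17] F. Murat, Ann. Scuola Norm. Sup. Pisa 5 (1978) 489; J. W. Robbin, R. C. Rogers and B. Temple, Trans. Amer. Math. Soc. 303 (1987) 609.

[18] S.-N. Chow and R. Lauterbach, Nonlinear Anal. 12 (1988) 51; H. Kielhöfer, J. Funct. Anal. 77 (1988) 1; J. Pejsachowicz and N. Waterstraat, arXiv:1307.1043.

[19] S. Łojasiewicz, *Ensembles semi-analytiques*, IHÉS lecture notes (1965).
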